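\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{AssumptionA}{Assumption A}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\bK}{\mathbf K}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}
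\newcommand{\GL}{\mathsf{GL}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\MdR}{M_{\mathsf{dR}}}
\newcommand{\MDol}{M_{\mathsf{Dol}}}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal H}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Hodge numbers of moduli spaces of parabolic connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we compute the coherent cohomology of all sheaves of algebraic
differential forms on the moduli space of parabolic logarithmic connections on a
curve. The genus, rank, flags and residual eigenvalues are arbitrary, and the
parabolic weights are generic. Although the moduli space is not compact, we prove
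that its Hodge numbers are finite, that its Hodge to de Rham spectral sequence
degenerates at the first page, and that its Hodge filtration is opposite to the
perverse filtration of the Hitchin map. In particular, all regular functions are
locally constant and the structure sheaf has no higher cohomology. This extends
to all ranks and genera a theorem of Arinkin and Lysenko for the four-punctured
sphere. Along the way, we show that the perverse filtration is multiplicative,
including for $\SL(n,\C)$ with $n$ composite. The proof follows the
$\C^*$-flow of parabolic $\lambda$-connections to systems of Hodge bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli space $\MdR$ of logarithmic connections with generic fixed residual
eigenvalues on a compact Riemann surface has two close relatives. It is
biholomorphic to a character variety, which is affine, and it is diffeomorphic to
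a moduli space $\MDol$ of parabolic Higgs bundles, which is proper over an affine
space. Both relatives have many regular functions. As an algebraic variety,
however, $\MdR$ is expected to behave more like a compact space. In the geometric
Langlands correspondence its structure sheaf should match the Whittaker object,
and this leads to the prediction
\begin{equation}\label{eq:prediction}
H^0(\MdR,\cO)=H^0(\MdR,\C),\qquad H^q(\MdR,\cO)=0\quad\text{for }q>0.
\end{equation}

In rank one, \eqref{eq:prediction} underlies the Fourier transform of Laumon and
Rothstein \cite{Laumon,Rothstein}. In rank two it was proved for the
four-punctured sphere by Arinkin--Lysenko \cite{AL}, and it is a step in
Arinkin's proof of the Langlands correspondence in that case \cite{Arinkin}; see
\cite{AF} for the confluent versions. Matsubara \cite{Matsubara} treated five
punctures. These proofs use explicit descriptions of the moduli space. In higher
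rank, the statement about $H^0$ is known in special cases, such as one puncture
with scalar residue \cite{BR}, and Biswas--Inaba--Komyo--Saito \cite{BIKS} bound
the transcendence degree of the ring of regular functions in the parabolic
setting. Without punctures, \eqref{eq:prediction} follows from the proof of the
unramified geometric Langlands conjecture \cite{GR}. To our knowledge the general
parabolic case has remained open.

The purpose of this paper is to prove \eqref{eq:prediction} in every rank and
genus, and to compute all the groups $H^q(\MdR,\Omega^p)$. The answer settles a
second problem. For a Lagrangian fibration of a projective irreducible symplectic
manifold, Shen--Yin \cite{SY1} proved that the perverse numbers of the fibration
are the Hodge numbers of the total space. This cannot hold for a Hitchin system,
whose total space has infinite Hodge numbers. A substitute in the derived category
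of the base was conjectured in \cite{SY2} and proved by Schnell \cite{Schnell}.
We show that the numerical identity does hold for Hitchin systems, provided that
the Hodge numbers are taken on $\MdR$.

\subsection{Coherent cohomology of the de Rham space}
Fix a compact Riemann surface $X$ of any genus and a nonempty finite set
$D\subset X$. We consider bundles of rank $n$ and degree $e$ with a flag at each
$x\in D$. The graded pieces of the flag have dimensions $m_j(x)$ and weights
$\alpha_j(x)$, normalized so that the parabolic degree is zero. The determinant
may be free or fixed, and we call these the $\GL(n,\C)$ and $\SL(n,\C)$ cases.
Precise definitions are in \S\ref{sec:moduli}. Our only hypothesis is the usual
one which rules out strictly semistable objects.

\begin{AssumptionA}
There are no integers $0<n'<n$, $e'$ and $0\le m'_j(x)\le m_j(x)$ such that
$\sum_j m'_j(x)=n'$ for all $x\in D$ and $e'+\sum_{x,j}m'_j(x)\alpha_j(x)=0$.
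\end{AssumptionA}

Let $\MdR$ be the moduli space of stable parabolic logarithmic connections whose
residues act on the graded pieces by given scalars $\nu_j(x)\in\C$. No genericity
is required of $\nu$. Let $\MDol$ be the moduli space of stable strongly parabolic
Higgs bundles of the same type. Both are smooth, of the same even dimension $2d$.
Throughout, coherent cohomology is algebraic.

\begin{Theorem}\label{thm:O}
Under Assumption A, every regular function on $\MdR$ is locally constant, and
$H^q(\MdR,\cO)=0$ for all $q>0$.
\end{Theorem}

The family of $\lambda$-connections identifies $H^*(\MdR,\C)$ with
$H^*(\MDol,\C)$, and we write $H^*$ for this common algebra. It has two
filtrations. The first is the increasing perverse filtration $P$ of the Hitchin
map, normalized to run from $0$ to $2d$. The second is the decreasing filtration
\[
F^pH^k=\im\big(\HH^k(\MdR,\Omega^{\ge p})\to H^k\big).
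\]
No condition is imposed on forms at infinity, so $F$ is not the filtration of
Deligne's mixed Hodge structure on $\MdR$. Our main result is the following.

\begin{Theorem}\label{thm:main}
Under Assumption A:
\begin{enumerate}
\item the groups $H^q(\MdR,\Omega^p)$ are finite dimensional, and the Hodge to de
Rham spectral sequence of $\MdR$ degenerates at $E_1$;
\item $H^k=F^{p+1}H^k\oplus P_pH^k$ for all $p$ and $k$.
\end{enumerate}
In particular, there are canonical isomorphisms
\[
H^q(\MdR,\Omega^p)\cong\Gr^P_pH^{p+q}(\MDol,\C),
\]
and the Hodge numbers of $\MdR$ do not depend on $\nu$.
\end{Theorem}

\subsection{The perverse filtration}
The isomorphisms above respect products.

\begin{Theorem}\label{thm:mult}
Under Assumption A, $P_rH^*\cup P_{r'}H^*\subset P_{r+r'}H^*$. The subspaces
$F^pH^{p+q}\cap P_pH^{p+q}$ therefore form a bigrading of the algebra $H^*$ which
splits $P$, and
\[
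H^*(\MDol,\C)\cong\bigoplus_{p,q}H^q(\MdR,\Omega^p)
\]
as bigraded algebras.
\end{Theorem}

Multiplicativity of $P$ is predicted by the $P=W$ conjecture of de
Cataldo--Hausel--Migliorini \cite{dCHM}, and for $\GL(n,\C)$ in coprime degree it
is equivalent to that conjecture \cite{dCMS1}. The conjecture is a theorem for
$\GL(n,\C)$ \cite{MS,HMMS,MSY}, with a parabolic version in \cite{HMMS}, and for
$\SL(n,\C)$ with $n$ prime \cite{dCMS2}. As far as we know, multiplicativity is
new for $\SL(n,\C)$ with $n$ composite. We do not prove $P=W$ in that case. None
of our three theorems uses $P=W$, or generation of the cohomology by tautological
classes. Combining Theorem \ref{thm:main} with $P=W$ gives the following.

\begin{Corollary}\label{cor:betti}
Let $X$ have genus at least two, let $\gcd(n,e)=1$, and let $\MdR$ parametrize
rank $n$ connections with a single pole, of residue $-e/n$. If $M_{\mathsf B}$ is
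the corresponding twisted $\GL(n,\C)$-character variety, then
\[
\dim H^q(\MdR,\Omega^p)=\dim\Gr^W_{2p}H^{p+q}(M_{\mathsf B},\C).
\]
\end{Corollary}

For example, the diagonal Hodge numbers of $\MdR$ are the Betti numbers of the
pure part of $H^*(M_{\mathsf B})$, which were recently determined by
Schiffmann--Vasserot \cite{SV}.

\subsection{Parabolic $\lambda$-connections}
Our starting point is the work of Collier--Fredrickson--Wentworth \cite{CFW} on
parabolic conformal limits, which builds on \cite{SimpsonStrata,CW}. They compare
connections and Higgs bundles inside a space of $\lambda$-connections where the
weights are fixed and the residual eigenvalues, or \emph{complex masses}, are
allowed to move. Every point of this space flows to a system of Hodge bundles, and
the comparison is made on the resulting Bia{\l}ynicki-Birula strata. We apply this
idea to cohomology classes instead of points.

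The stratification shows that the $\C^*$-weights on coherent cohomology are
bounded below. As a result every class on $\MdR$ has a leading term on $\MDol$,
and $H^*(\MdR,\Omega^p)$ is bounded by the cohomology of a differential $\delta$
on the infinite dimensional space $H^*(\MDol,\Omega^p)$. The key step is to show
that, after grading by $P$, the operator $\delta$ is conjugate to the de Rham
differential. The conjugation is the symmetry of Shen--Yin and Schnell, which
exchanges form degree and perversity. To use it we need the relative hard
Lefschetz theorem for a complex class which is usually not ample. We obtain this
by moving the complex masses.

\subsection{Organization of paper}
In \S\ref{sec:moduli} we set up the moduli spaces, compute their Kodaira--Spencer
class and prove its Lefschetz property. In \S\ref{sec:hodge} we study the Hodge
cohomology of a Lagrangian fibration, without reference to moduli. The three
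theorems are proved in \S\ref{sec:strat}, and \S\ref{sec:examples} gives examples.
The appendix recalls the ampleness of the parabolic determinant class.

\section{Parabolic objects and their deformations}\label{sec:moduli}

\subsection{The moduli spaces}
Fix $n\ge1$, an integer $e$, and for each $x\in D$ positive integers
$m_1(x),\dots,m_{n_x}(x)$ with sum $n$. A \emph{parabolic bundle} is a bundle $E$
of rank $n$ and degree $e$ with flags
\[
E_x=E_{x,1}\supset\cdots\supset E_{x,n_x}\supset E_{x,n_x+1}=0
\]
such that $\gr_{x,j}E=E_{x,j}/E_{x,j+1}$ has dimension $m_j(x)$. The weights are
real numbers with
\[
\alpha_1(x)<\cdots<\alpha_{n_x}(x)<\alpha_1(x)+1,\qquad
e+\sum_{x,j}m_j(x)\alpha_j(x)=0.
\]
The second condition loses no generality, because adding a constant to the weights
at one point does not change slope stability. Let
\[
\fa=\Big\{a=(\lambda,\mu)\ \Big|\ \lambda\in\C,\ \mu_j(x)\in\C,\
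\lambda e+\sum_{x,j}m_j(x)\mu_j(x)=0\Big\}.
\]

\begin{Definition}[{\sc $a$-connection}]
For $a=(\lambda,\mu)$, an $a$-connection on a parabolic bundle $E$ is a
$\C$-linear map $\nabla:E\to E\otimes K_X(D)$ such that
$\nabla(fs)=\lambda s\otimes df+f\nabla s$ and
\[
(\Res_x\nabla-\mu_j(x))E_{x,j}\subset E_{x,j+1}\quad\text{for all }x,j.
\]
It is \emph{stable} if every nonzero proper $\nabla$-invariant subbundle, with the
induced flags and weights, has negative parabolic degree.
\end{Definition}

In the $\SL(n,\C)$ case we also fix a logarithmic connection $(L,\nabla_L)$ of
rank one and degree $e$, and we require
$\det(E,\nabla)\cong(L,\lambda\nabla_L)$. We then replace $\fa$ by the subspace on
which $\sum_jm_j(x)\mu_j(x)=\lambda\Res_x\nabla_L$ for all $x$.

Let $\cP\to\fa$ be the moduli space of stable $a$-connections. The group $\C^*$
acts by $\xi\cdot(a,E,\nabla)=(\xi a,E,\xi\nabla)$. Write $\fa_0$ and $\fa_1$ for
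the loci $\lambda=0$ and $\lambda=1$ in $\fa$. Then $\MDol$ is the fiber of $\cP$
over $0$, and $\MdR$ is the fiber over a point $(1,\nu)\in\fa_1$. The preimage
$\widetilde M$ of $\fa_0$ parametrizes Higgs bundles with varying complex masses.
The characteristic polynomial defines Hitchin maps
\[
\widetilde\pi:\widetilde M\to B\times\fa_0,\qquad \pi:\MDol\to B,\qquad
B=\bigoplus_{k=1}^nH^0(K_X^k(kD)).
\]
We do not need these maps to be surjective. We assume that $\cP$ is nonempty. By
Assumption A a small change of weights does not affect stability, so we also take
$\alpha$ to be rational.

\begin{Proposition}[{\sc basic properties}]\label{prop:basic}
\leavevmode
\begin{enumerate}
\item $\cP$ is quasi-projective, and there is a universal family $\EE$ on
$X\times\cP$.
\item $\cP\to\fa$ is smooth of constant relative dimension $2d$. It has a
nondegenerate relative $2$-form $\sigma$ with $\xi^*\sigma=\xi\sigma$, and
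$\sigma$ is closed on $\MDol$.
\item For every $y\in\cP$ the limit $\lim_{\xi\to0}\xi\cdot y$ exists.
\item The maps $\widetilde\pi$ and $\pi$ are projective. The components of $\pi$
Poisson commute, and the fibers of $\pi$ have dimension at most $d$.
\end{enumerate}
\end{Proposition}

\begin{proof}
These facts are known, and we indicate their sources. The moduli space is
constructed in \cite{Yokogawa,Inaba,Alfaya}. By Assumption A the integers $e$ and
$m_j(x)$ have no common factor. Some product of powers of $\det R\Gamma(E)$ and
the $\det\gr_{x,j}E$ therefore has weight one for scalar automorphisms, and a
universal family exists.

Deformations with $a$ fixed are governed by the complex
\begin{equation}\label{eq:complex}
\mathscr C=\big[\mathrm{ParEnd}(E)\xrightarrow{\ \nabla\ }
\mathrm{SParEnd}(E)\otimes K_X(D)\big]
\end{equation}
of parabolic and strongly parabolic endomorphisms, or by its traceless part for
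$\SL(n,\C)$. This complex is self-dual, and $\sigma$ is the Serre duality pairing
on $\HH^1(\mathscr C)$; see \cite{Inaba,LM}. Stable objects are simple, so
$\HH^2(\mathscr C)$ is detected by the trace. The trace of an obstruction is the
obstruction for the determinant, and this vanishes by the equation defining $\fa$.
On $\MDol$ the form $\sigma$ is, up to sign, the differential of the Liouville
form.

Part (3) is \cite[Prop.\ A.3]{CFW}, the parabolic version of
\cite{SimpsonStrata}. Its proof makes no use of the determinant.

Properness of the Hitchin map is proved in \cite{Yokogawa}, and for Poisson
commutativity see \cite{Hitchin,LM}. The projective variety $\pi^{-1}(0)$ is
covered by the repelling sets of the fixed components. These have dimension $d$,
since at a fixed point $\sigma$ pairs the tangent weights $k$ and $1-k$.
Semicontinuity and the $\C^*$-action give the bound for the other fibers.
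\end{proof}

\subsection{The Kodaira--Spencer class}
Let $\rho$ denote the projection along $X$. For $a=(\lambda,\mu)$ put
\begin{equation}\label{eq:eta}
\eta_a=\lambda\,\rho_*\ch_2(\EE)+\sum_{x,j}\mu_j(x)\,c_1(\gr_{x,j}\EE)
\ \in\ \Pic(\cP)\otimes\C.
\end{equation}
Tensoring $\EE$ with a line bundle $N$ from $\cP$ adds
$(\lambda e+\sum m_j(x)\mu_j(x))c_1(N)=0$. Hence $\eta_a$ does not depend on the
choice of $\EE$. We use the same symbol for its restrictions, and for its classes
in Hodge and singular cohomology.

\begin{Proposition}[{\sc Kodaira--Spencer class}]\label{prop:KS}
Let $\kappa_a\in H^1(\MDol,T)$ be the Kodaira--Spencer class of $\cP\to\fa$ at $0$
in the direction $a$. Then $\kappa_a\lrcorner\,\sigma=\pm\eta_a$ in
$H^1(\MDol,\Omega^1)$.
\end{Proposition}

\begin{proof}
The $\SL(n,\C)$ family is a smooth subfamily of the $\GL(n,\C)$ family, and both
sides are compatible with restriction. So we may assume that the determinant is
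free. Write $M=\MDol$, let $(\EE,\Phi)$ be the universal Higgs bundle, and write
$\mathscr C=[\mathscr E\to\mathscr S]$ for \eqref{eq:complex} on $X\times M$.

Local $a$-connections on $\EE$ along $X$ form a torsor under $\mathscr S$. Let
$\theta(a)\in H^1(X\times M,\mathscr S)$ be its class. Local flag preserving
connections along $M$ form a torsor with class
$\beta\in H^1(X\times M,\mathscr E\otimes\Omega^1_M)$. We claim that
\begin{equation}\label{eq:KS}
\kappa_a\lrcorner\,\sigma=\pm\int_X\tr(\theta(a)\cup\beta).
\end{equation}

If $\nabla$ is a local $a$-connection, then $\Phi+\epsilon\nabla$ is a local
deformation of $\Phi$ to an $\epsilon a$-connection over
$M\times\Spec\C[\epsilon]/\epsilon^2$. The obstruction
$o\in\HH^2(X\times M,\mathscr C)$ to a global deformation is therefore the image
of $\theta(a)$ under $\mathscr S[-1]\to\mathscr C$. By smoothness, deformations
exist over affine open subsets of $M$, so $o$ comes from
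$\HH^2(M,\tau_{\le1}R\rho_*\mathscr C)$. Its image in
$H^1(M,R^1\rho_*\mathscr C)=H^1(M,T)$ is represented by the differences of these
deformations, and so equals $\pm\kappa_a$.

The universal family gives a morphism $k:T[-1]\to R\rho_*\mathscr C$ which induces
the identity on $R^1\rho_*\mathscr C$. Its composition with
$\mathscr C\to\mathscr E$ is $\beta$. Thus $o=\pm k(\kappa_a)+o'$, where $o'$
comes from $H^2(M,R^0\rho_*\mathscr C)$. Now pair with $k$, using the duality
$R\rho_*\mathscr C\otimes R\rho_*\mathscr C\to\cO_M[-2]$. The first term gives
$\pm\kappa_a\lrcorner\,\sigma$. The second gives zero, since there is no nonzero
morphism $R^0\rho_*\mathscr C\otimes T[-1]\to\cO_M[-2]$. Finally,
$\mathscr S[-1]\to\mathscr C$ is dual to $\mathscr C\to\mathscr E$, so pairing $o$
with $k$ gives the right side of \eqref{eq:KS}. This proves the claim.

The integral in \eqref{eq:KS} is defined for any family of parabolic bundles and
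any $(\lambda,\mu)$, and it is linear in $(\lambda,\mu)$. The class $\theta(1,0)$
is the image of the Atiyah class of $\EE$ along $X$, and $\beta$ maps to the
Atiyah class along $M$. So $(1,0)$ contributes $\pm\rho_*\ch_2(\EE)$. The class
$\theta(0,\mu)$ is the coboundary of the scalars $\mu_j(x)$ in
\[
0\to\mathscr S\to\mathscr E\otimes K_X(D)\to
\bigoplus_{x,j}\End(\gr_{x,j}\EE)\to0.
\]
By the residue theorem it contributes $\pm\sum\mu_j(x)c_1(\gr_{x,j}\EE)$. To
compare the two signs, which are universal, take $\EE=\cO_X(x)\boxtimes N$. This
has a connection along $X$ with residue $-1$ at $x$, so $\theta(1,-1)=0$. Since
$\rho_*\ch_2(\EE)=c_1(N)=c_1(\EE_x)$, the signs agree.
\end{proof}

\subsection{Moving the complex masses}

\begin{Definition}[{\sc Lefschetz class}]
Let $f:Y\to S$ be a projective morphism with $Y$ smooth, and write
$\pH^i=\pH^i(Rf_*\C[\dim Y])$. A class $\eta\in\Pic(Y)\otimes\C$ is
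\emph{Lefschetz} for $f$ if $\eta^i:\pH^{-i}\to\pH^i$ is an isomorphism for every
$i\ge0$.
\end{Definition}

By the decomposition theorem \cite{BBD}, the complex $Rf_*\C[\dim Y]$ is the sum
of the $\pH^i[-i]$, these perverse sheaves are semisimple, and relatively ample
classes are Lefschetz.

\begin{Proposition}[{\sc Lefschetz property}]\label{prop:lefschetz}
For every $a\in\fa_1$, the class $\eta_a$ is Lefschetz for $\pi:\MDol\to B$.
\end{Proposition}

\begin{proof}
Let $U\subset\fa_1$ be the set of $a$ for which $\eta_a$ is Lefschetz for
$\widetilde\pi$. On the multiplicity spaces of the simple summands, $\eta_a^i$ is
a matrix of polynomials in $a$. Hence $U$ is Zariski open. It is nonempty by Lemma
\ref{lem:ample}. We show that $U=\fa_1$.

Let $\fa_0^\circ\subset\fa_0$ be the set of $\mu$ with the following two
properties. At each $x$ the $\mu_j(x)$ are distinct. Moreover,
$\sum m'_j(x)\mu_j(x)\ne0$ for all integers $0\le m'_j(x)\le m_j(x)$ such that
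$\sum_jm'_j(x)$ is independent of $x$ and $m'$ is not proportional to $m$. This
set is the complement of finitely many linear hyperplanes. If $\ell$ is a nonzero
linear form on $\fa_0$, then $\ell$ is a smooth function on $\widetilde M$. By
proper base change, $R\widetilde\pi_*\C$ has no vanishing cycles along $\ell=0$.
So no simple summand is supported in $\{\ell=0\}$. It follows that the Lefschetz
property can be tested on the preimage $\widetilde M^\circ$ of $\fa_0^\circ$.

Let $(E,\Phi)$ be a Higgs bundle with masses in $\fa_0^\circ$. If $E'$ is an
invariant subbundle with induced multiplicities $m'$, then the residue theorem for
$\tr(\Phi|_{E'})$ gives $\sum m'_j(x)\mu_j(x)=0$. So $m'$ is proportional to $m$,
and parabolic stability reduces to ordinary slope stability for invariant
subbundles. By Hensel's lemma, on the formal disk at $x$ there is a unique
$\Phi$-invariant splitting $E=\bigoplus_jE^{(j)}$ extending the eigenspace
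decomposition of the residue.

Given an integral point $k=(k_j(x))$ of $\fa_0$, modify $E$ by replacing each
$E^{(j)}$ with $E^{(j)}(k_j(x)\,x)$. The degree of an invariant subbundle changes
by $\sum m'_j(x)k_j(x)=0$, so stability is preserved. The masses and the
characteristic polynomial are unchanged, and so is the determinant in the
$\SL(n,\C)$ case. The construction works in families and gives an automorphism
$h_k$ of $\widetilde M^\circ$ over $B\times\fa_0^\circ$.

The normal bundle of $\{x\}\times\widetilde M^\circ$ is trivial. Hence the
modification does not change the bundles $\gr_{x,j}\EE$, and it adds
$\sum k_j(x)c_1(\gr_{x,j}\EE)$ to $\rho_*\ch_2(\EE)$. That is,
$h_k^*\eta_a=\eta_{a+k}$. The proper closed subset $\fa_1\setminus U$ is therefore
invariant under a Zariski dense group of translations, and so it is empty.

It remains to restrict to $\mu=0$. We cut $\fa_0$ down by one linear equation at a
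time. At each step the vanishing cycles are zero, as above. On each perverse
cohomology sheaf, restriction shifted by $[-1]$ then agrees with the nearby cycle
functor, which preserves perversity. So the perverse cohomology sheaves for
$\widetilde\pi$ restrict, up to shift, to those for $\pi$, compatibly with
$\eta_a$.
\end{proof}

\section{Hodge theory of Lagrangian fibrations}\label{sec:hodge}

In this section $M$ is any smooth quasi-projective variety of dimension $2d$ with
an algebraic symplectic form $\sigma$, and
\[
\pi=(f_1,\dots,f_N):M\to B=\C^N
\]
is a projective morphism such that $\{f_i,f_j\}=0$ and all fibers have dimension
at most $d$. Put
\[
\sH^{p,q}=H^q(M,\Omega^p),\qquad \sH=\bigoplus_{p,q}\sH^{p,q}.
\]
The exterior derivative induces $\partial:\sH^{p,q}\to\sH^{p+1,q}$, and
$(\sH,\partial)$ is the $E_1$ page of the Hodge to de Rham spectral sequence. We
use the Koszul sign rule for the total degree, and we write $L_\eta$ for cup
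product with $\eta$. The perverse filtration is
\[
P_rH^k(M,\C)=\im\Big(\HH^{k-2d}\big(B,{}^{\mathfrak p}\tau_{\le r-d}
(R\pi_*\C[2d])\big)\to H^k(M,\C)\Big).
\]

\subsection{The decomposition theorem}
We use the following result \cite[Thm.\ 5.3.1]{Saito1}, \cite{Saito2}. See also
\cite{SY2,Schnell} for accounts in the present context.

\begin{Theorem}[{\sc Saito}]\label{thm:saito}
The filtered direct image $R\pi_*(\Omega^\bullet_M\otimes\pi^*\mathscr D_B)[2d]$
is strict. In the filtered derived category of right $\mathscr D_B$-modules it is
isomorphic to $\bigoplus_i\cH_i[-i]$, where $\cH_i$ underlies a polarizable pure
Hodge module with perverse sheaf $\pH^i(R\pi_*\Q[2d])$. The first Chern class of a
line bundle acts by morphisms of Hodge modules $\cH_i\to\cH_{i+2}(1)$. For a
relatively ample line bundle its $i$-th power is an isomorphism
$\cH_{-i}\cong\cH_i(i)$. The $P_rH^k(M,\Q)$ are mixed Hodge substructures.
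\end{Theorem}

We make the associated graded complex explicit. Let
$(A=\bigoplus A^{p,q},\check d)$ be the \v Cech complex of
$\bigoplus_p\Omega^p_M$ for a finite affine cover, and let
$\varepsilon_j=df_j\wedge$. Let $S=\C[s_1,\dots,s_N]$, where $s_j$ has bidegree
$(-1,1)$, and set
\[
\bK=\Big(A\otimes S,\ \check d+\sum_js_j\varepsilon_j\Big).
\]
The differential has bidegree $(0,1)$. We regard $\bK$ as a complex of $S$-modules
with cohomological degree $p+q$. It computes the global sections of the associated
graded of $R\pi_*(\Omega^\bullet_M\otimes\pi^*\mathscr D_B)$, and
$\bK\otimes_S^{\mathbf L}\C=A$. Define
\[
P_r\sH=\im\Big(H^*\big(\tau_{\le r+d}\bK\otimes^{\mathbf L}_S\C\big)\to\sH\Big),
\qquad \sV_r^{p,q}=\Gr^P_r\sH^{p,q},\qquad \sV=\bigoplus_r\sV_r .
\]
Theorem \ref{thm:saito} has three consequences.

\begin{enumerate}
\item[(a)] The complex $\bK$ is quasi-isomorphic to the sum of its shifted
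cohomology modules. In particular the map defining $P_r\sH$ is injective.
\item[(b)] Applying the de Rham functor, the Hodge to de Rham spectral sequence of
$M$ becomes a finite direct sum of spectral sequences indexed by $r$. This
decomposition splits $P$ on $\sH$ and on $H^*(M,\C)$. The $r$-th summand has first
page $(\sV_r,\partial)$ and converges to $\Gr^P_rH^*(M,\C)$.
\item[(c)] For $\eta\in\Pic(M)\otimes\C$ we have $L_\eta P_r\sH\subset P_{r+2}\sH$.
If $\eta$ is Lefschetz, then $L_\eta^i:\sV_{d-i}\to\sV_{d+i}$ is bijective.
\end{enumerate}

The last statement needs a comment when $\eta$ is not rational. Using an ample
class, view $\eta^i$ as an element of the finite dimensional algebra
$\End(\cH_{-i})\otimes\C$, where endomorphisms are those of the Hodge module. It
is invertible on the complex perverse sheaf, so its inverse is a polynomial in it.
The inverse thus preserves the Hodge filtration, and $\eta^i$ is a filtered
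isomorphism.

\begin{Lemma}\label{lem:amplitude}
If $q>r$, then $P_r\sH^{p,q}=0$. Moreover, $\sV_r=0$ unless $0\le r\le2d$.
\end{Lemma}

\begin{proof}
By (c) for an ample class, $\sV_r^{p,q}\cong\sV_{2d-r}^{p+d-r,\,q+d-r}$. Since $B$
is affine and the fibers have dimension at most $d$, coherent cohomology on $M$
vanishes above degree $d$. Hence $\sV^{p,q}_r=0$ for $q>r$. Both statements
follow.
\end{proof}

\subsection{The symplectic star}
We recall a fact about $\mathfrak{sl}_2$. Let $(L,h,\Lambda)$ be an
$\mathfrak{sl}_2$-triple acting on a vector space, where $L$ raises weights and
$h$ is diagonalizable with finitely many eigenvalues. The Weil element
$w=e^Le^{-\Lambda}e^L$ maps weight $k$ to weight $-k$, and $w^2=(-1)^k$ on weight
$k$. If an operator $T$ has weight $1$ and $[L,T]=0$, then it generates a standard
representation under the adjoint action, unless it is zero. The same is true if
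$T$ has weight $-1$ and $[L,[L,T]]=0$. In these two cases, respectively,
\begin{equation}\label{eq:weil}
w^{-1}Tw=\pm[\Lambda,T]\qquad\text{and}\qquad wTw^{-1}=\pm[L,T].
\end{equation}

Wedge product with $\sigma$ and contraction with the Poisson bivector, suitably
signed, give a triple $(L_\sigma,\,p-d,\,\Lambda_\sigma)$ on
$\bigoplus_p\Omega_M^p$. Its Weil element $w_\sigma:\Omega^p\to\Omega^{2d-p}$ is
$\cO_M$-linear. Up to signs it is the symplectic star operator of
\cite{Brylinski}. By \eqref{eq:weil}, the operator
\[
\iota_j=w_\sigma^{-1}\varepsilon_jw_\sigma
\]
is, up to sign, contraction with the Hamiltonian vector field of $f_j$. Since
$\{f_i,f_j\}=0$, all the operators $\varepsilon_i$ and $\iota_j$ anticommute.

Let $S'=\C[t_1,\dots,t_N]$ and
\[
\bK'=\Big(A\otimes S',\ \check d+\sum_jt_j\iota_j\Big).
\]
This is a complex of $S'$-modules in which $A^{p,q}\otimes S'$ has cohomological
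degree $q-p$. Put
\[
Q_c\sH=\im\Big(H^*\big(\tau_{\le c}\bK'\otimes^{\mathbf L}_{S'}\C\big)\to\sH\Big).
\]
The map $w_\sigma$, together with $t_j\mapsto s_j$, identifies $\bK'$ with
$\bK[2d]$. Hence
\begin{equation}\label{eq:wQ}
w_\sigma(Q_c\sH)=P_{c+d}\sH.
\end{equation}

The next proposition is a form of Schnell's relative hard Lefschetz theorem for
the symplectic form \cite{Schnell}, and the comparison of the two Koszul complexes
is also his idea. We give a proof because we have not assumed that the image of
$\pi$ is smooth.

\begin{Proposition}[{\sc star and perversity}]\label{prop:star}
For all $p,q,r,c$ we have
\[
w_\sigma(P_r\sH^{p,q})=P_{r+d-p}\sH^{2d-p,q},\qquad
Q_c\sH^{p,q}=P_{c+p}\sH^{p,q}.
\]
\end{Proposition}

\begin{proof}
We first show that $P_{c+p}\sH^{p,q}\subset Q_c\sH$. Adjoin to $\bK$ odd variables
$y_j$ of bidegree $(-1,0)$ whose differentials are the $s_j$. This is the Koszul
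model for $\otimes_S^{\mathbf L}\C$. Set
\[
\widetilde A_r=(\tau_{\le r+d}\bK)\otimes{\textstyle\bigwedge}(y_1,\dots,y_N).
\]
This complex is bigraded, its differential $\widetilde d$ preserves the first
degree $p$, and it vanishes for $p>2d$. Setting $s_j=y_j=0$ gives a map
$\widetilde A_r\to A$. By (a), this identifies the cohomology of $\widetilde A_r$
with $P_r\sH$.

The operator $\iota_j$ anticommutes with the differential of $\bK$ and lowers the
cohomological degree by one. It therefore maps $\tau_{\le k}\bK$ into
$\tau_{\le k-1}\bK$, and $\widetilde A_r^{p,\bullet}$ into
$\widetilde A_{r-1}^{p-1,\bullet}$. So the $\iota_j$ act on
\[
R_c=\bigoplus_{p=0}^{2d}\widetilde A_{c+p}^{p,\bullet},
\]
where we let them act by zero on the summand $p=0$. The map $R_c\to A$ commutes
with the $\iota_j$. We obtain a morphism of complexes of $S'$-modules
\[
\bK'_c:=\Big(R_c\otimes S',\ \widetilde d+\sum_jt_j\iota_j\Big)\longrightarrow\bK'.
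\]

Filter $\bK'_c$ by the index $p$. This is a finite filtration by subcomplexes,
with quotients $(\widetilde A^{p,\bullet}_{c+p},\widetilde d)\otimes S'$. It
follows that $\bK'_c\otimes^{\mathbf L}_{S'}\C=R_c$. The cohomology of the $p$-th
quotient is $P_{c+p}\sH^{p,\bullet}\otimes S'$, and by Lemma \ref{lem:amplitude}
this lies in degrees $q-p\le c$. So $\bK'_c$ has no cohomology above degree $c$,
and in the derived category $\bK'_c\to\bK'$ factors through $\tau_{\le c}\bK'$.
Applying $\otimes^{\mathbf L}_{S'}\C$ gives the inclusion.

By \eqref{eq:wQ} we now have
$w_\sigma(P_r\sH^{p,q})\subset P_{r+d-p}\sH^{2d-p,q}$ for all $p$ and $r$. Apply
this with $(2d-p,\,r+d-p)$ in place of $(p,r)$, and use $w_\sigma^2=\pm1$. This
gives the opposite inclusion. The formula for $Q$ then follows from \eqref{eq:wQ}.
\end{proof}

\subsection{Products}
Unlike $\bK$, the complex $\bK'$ is an algebra. This has the following
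consequence.

\begin{Theorem}[{\sc multiplicativity}]\label{thm:hodgemult}
We have $P_r\sH\cup P_{r'}\sH\subset P_{r+r'}\sH$.
\end{Theorem}

\begin{proof}
Contraction with a vector field is a derivation. So $\bK'$ computes the
hypercohomology of a sheaf of differential graded $S'$-algebras, and there is a
product $\bK'\otimes^{\mathbf L}_{S'}\bK'\to\bK'$ which reduces to the cup product
modulo the $t_j$. The complex
$\tau_{\le c}\bK'\otimes^{\mathbf L}_{S'}\tau_{\le c'}\bK'$ has no cohomology
above degree $c+c'$. Its map to $\bK'$ therefore factors through
$\tau_{\le c+c'}\bK'$. Hence $Q_c\cup Q_{c'}\subset Q_{c+c'}$. Form degrees add
under products, so Proposition \ref{prop:star} finishes the proof.
\end{proof}

\subsection{Exchanging two differentials}
Let $\eta\in\Pic(M)\otimes\C$, and define $\kappa\in H^1(M,T)$ by
$\kappa\lrcorner\,\sigma=\eta$. Contraction with $\kappa$ is an operator
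$\iota_\kappa$ of bidegree $(-1,1)$ on $\sH$. Put
\[
\delta=[\partial,\iota_\kappa]:\sH^{p,q}\to\sH^{p,q+1}.
\]

\begin{Theorem}[{\sc exchange of differentials}]\label{thm:exchange}
Suppose that $\eta$ is Lefschetz, that $\delta^2=0$ and $[L_\eta,\delta]=0$, and
that the Hodge to de Rham spectral sequence of $M$ degenerates at $E_2$. Then for
all $r$ and $k$,
\[
\dim H^k(\sH^{2d-r,\bullet},\delta)\le\dim\Gr^P_rH^{r+k}(M,\C).
\]
\end{Theorem}

\begin{proof}
Put $\partial'=w_\sigma^{-1}\partial w_\sigma$. Since $\sigma$ is closed,
\eqref{eq:weil} gives $\partial'=\pm[\Lambda_\sigma,\partial]$. For a local vector
field $v$ we have $[\Lambda_\sigma,(v\lrcorner\,\sigma)\wedge]=\pm\iota_v$, and so
$\iota_\kappa=\pm[\Lambda_\sigma,L_\eta]$. As $[\partial,L_\eta]=0$, the Jacobi
identity gives
\begin{equation}\label{eq:delta}
\delta=\pm[L_\eta,\partial'].
\end{equation}

By (b), $\partial$ preserves $P$. Proposition \ref{prop:star} then shows that
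$\partial'P_r\subset P_{r-1}$, and \eqref{eq:delta} shows that
$\delta P_r\subset P_{r+1}$. Thus $\partial,\partial',\delta,L_\eta$ induce
operators on $\sV$ which change $r$ by $0,-1,1,2$. The map $w_\sigma$ also induces
an automorphism of $\sV$. We keep the same notation, and the identities above
continue to hold on $\sV$.

By (c), $L_\eta$ and the grading $r-d$ extend to an $\mathfrak{sl}_2$-triple on
$\sV$. By uniqueness, its lowering operator has bidegree $(-1,-1)$ in $(p,q)$. Let
$w_\eta$ be its Weil element. For this triple $\partial'$ has weight $-1$, and
$[L_\eta,[L_\eta,\partial']]=0$ by hypothesis. So \eqref{eq:weil} gives
$w_\eta\partial'w_\eta^{-1}=\pm\delta$. Therefore
\[
\Theta=w_\eta w_\sigma^{-1}\qquad\text{satisfies}\qquad
\Theta\,\partial\,\Theta^{-1}=\pm\delta .
\]
Its effect on degrees is
\[
\sV_r^{p,q}\xrightarrow{\ w_\sigma^{-1}\ }\sV_{r+d-p}^{2d-p,\,q}
\xrightarrow{\ w_\eta\ }\sV_{d+p-r}^{2d-r,\ p+q-r}.
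\]

It follows that $H^k(\sV^{2d-r,\bullet},\delta)$ is isomorphic to the cohomology
of $(\sV_r,\partial)$ in total degree $r+k$. By (b) and degeneration at $E_2$, the
latter has the dimension of $\Gr^P_rH^{r+k}(M,\C)$. Finally,
$(\sV^{2d-r,\bullet},\delta)$ is the associated graded of
$(\sH^{2d-r,\bullet},\delta)$ for the finite filtration by the subcomplexes
$\bigoplus_qP_{c+q}\sH^{2d-r,q}$. This gives the inequality.
\end{proof}

\begin{Remark}
For a Lagrangian fibration onto a smooth base $B$, Matsushita's theorem
\cite{Matsushita,Schnell} identifies $R^q\pi_*\cO$ with $\Omega^q_B$. On
$\sH^{0,\bullet}$ the operator $\delta$ then becomes the exterior derivative of
the base, and the estimate for $\cO$ reduces to the Poincar\'e lemma. The
cohomology of $\cO$ on the stack of Higgs bundles was described in this way by
Frenkel--Teleman \cite{FT}.
\end{Remark}

\section{Stratifications and Hodge numbers}\label{sec:strat}

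Fix $a=(1,\nu)\in\fa_1$, and let $\lambda:\cM\to\C$ be the restriction of $\cP$ to
the line through $a$. The fibers over $0$ and $1$ are $\MDol$ and $\MdR$, and
$\cM\setminus\MDol\cong\MdR\times\C^*$. We use the notation of \S\ref{sec:hodge}
with $M=\MDol$. Weights are normalized so that the function $\lambda$ has weight
one.

By Proposition \ref{prop:basic}, $\cM$ is smooth and quasi-projective, all limits
as $\xi\to0$ exist, and the fixed locus is projective. That is, $\cM$ is
semiprojective. Since $\lambda$ is smooth and equivariant, restriction from
$H^*(\cM,\C)$ to the cohomology of any fiber is an isomorphism, and these groups
have pure Hodge structures \cite[Thm.\ B.1]{HLRV}, \cite[\S1.3]{HRV}. This is the
identification $H^*(\MdR,\C)=H^*(\MDol,\C)=H^*$ of the introduction.

\subsection{The Bia{\l}ynicki-Birula strata}
Let $\cF^i$ be the components of the fixed locus, and let $\cW^i$ be the set of
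points whose limit lies in $\cF^i$. Each $\cW^i$ is smooth and locally closed, and
$\cW^i\to\cF^i$ is a bundle of affine spaces \cite{BB}. The $\cW^i$ cover $\cM$ by
Proposition \ref{prop:basic}(3). Using an equivariant projective embedding, we
order them so that $\cW^1\cup\dots\cup\cW^i$ is open for every $i$. The following
argument is of the type used in \cite{Teleman}.

\begin{Lemma}[{\sc weights are bounded below}]\label{lem:weights}
Let $\cV$ be a $\C^*$-equivariant vector bundle on $\cM$. Then the weights of
$H^*(\cM,\cV)$ are bounded below.
\end{Lemma}

\begin{proof}
By the long exact sequences for cohomology with supports, it is enough to treat
the local cohomology of $\cV$ along one stratum $\cW\to\cF$. Let $\mathcal N$ be
the normal bundle of $\cW$. The only nonzero local cohomology sheaf has an
increasing exhaustive filtration with quotients
\[
\mathcal G_k=\cV|_\cW\otimes\det\mathcal N\otimes\mathrm{Sym}^k\mathcal N,
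\qquad k\ge0.
\]
Along $\cF$ the equations of $\cW$ have negative weights, so $\mathcal N|_\cF$ has
positive weights. The map $\cW\to\cF$ is affine, and the direct image of
$\cO_\cW$ is nonnegatively graded with $\cO_\cF$ in weight zero. By the graded
Nakayama lemma, the weights of the direct image of $\mathcal G_k$ are at least the
smallest weight of $\cV|_\cF$. This bound is independent of $k$.
\end{proof}

Let $\mathsf N^{p,q}=H^q(\cM,\Omega^p_{\cM/\C})$, a graded $\C[\lambda]$-module.
Multiplication by $\lambda$ gives a long exact sequence
\begin{equation}\label{eq:les}
\cdots\to\mathsf N^{p,q}\xrightarrow{\ \lambda\ }\mathsf N^{p,q}
\xrightarrow{\ \mathrm{res}\ }\sH^{p,q}\xrightarrow{\ b\ }\mathsf N^{p,q+1}
\xrightarrow{\ \lambda\ }\cdots
\end{equation}
Let $\delta$ be the operator of \S\ref{sec:hodge} for $\eta=\eta_a$.

\begin{Proposition}[{\sc leading terms}]\label{prop:bockstein}
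We have $\delta^2=0$ and $[L_\eta,\delta]=0$. Moreover,
\[
\dim H^q(\MdR,\Omega^p)\le\dim H^q(\sH^{p,\bullet},\delta).
\]
\end{Proposition}

\begin{proof}
Trivialize $\cM$ modulo $\lambda^2$ over an affine cover of $\MDol$. The
transition maps are $1+\lambda v_{ij}$, where the vector fields $v_{ij}$ represent
$\kappa_a$. They act on relative forms by $1+\lambda\,\mathrm{Lie}_{v_{ij}}$. By
Cartan's formula and Proposition \ref{prop:KS},
\[
\mathrm{res}\circ b=\pm[\partial,\iota_{\kappa_a}]=\pm\delta.
\]
Hence $\delta^2=0$. The class $\eta$ extends to $\mathsf N^{1,1}$ by
\eqref{eq:eta}, so $L_\eta$ commutes with $\delta$.

Let $\mathsf T\subset\mathsf N^{p,q}$ be the torsion submodule. The quotient
$\mathsf N^{p,q}/\mathsf T$ is graded and torsion free, and by Lemma
\ref{lem:weights} its weights are bounded below. It is therefore free, with basis
any homogeneous lift of a homogeneous basis of its reduction modulo $\lambda$.
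Since $\mathsf N^{p,q}[\lambda^{-1}]=H^q(\MdR,\Omega^p)\otimes\C[\lambda^{\pm1}]$,
we get
\[
\dim H^q(\MdR,\Omega^p)
=\dim\mathsf N^{p,q}/(\lambda\mathsf N^{p,q}+\mathsf T)
=\dim\mathrm{res}(\mathsf N^{p,q})/\mathrm{res}(\mathsf T).
\]
By \eqref{eq:les}, $\mathrm{res}(\mathsf N^{p,q})\subset\ker\delta$ and
$\im\delta\subset\mathrm{res}(\mathsf T)$. The inequality follows.
\end{proof}

\subsection{The Dolbeault fiber}
We next check the remaining hypothesis of Theorem \ref{thm:exchange}. For related
degeneration results see \cite{KP}.

\begin{Lemma}\label{lem:E2}
The Hodge to de Rham spectral sequence of $\MDol$ degenerates at $E_2$. The
filtration $F_{\mathsf{Dol}}$ which it induces on $H^*$ is Deligne's Hodge
filtration.
\end{Lemma}

\begin{proof}
If $v$ generates the $\C^*$-action, then $\partial\iota_v+\iota_v\partial$ acts on
$\sH$ by the weight. So the part of $(\sH,\partial)$ of nonzero weight is acyclic.

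For weight zero we use the compactification of \cite{Hausel},
\[
\overline M=\big[\big((\MDol\times\C)\setminus(\pi^{-1}(0)\times\{0\})\big)/\C^*\big],
\qquad \xi\cdot(y,z)=(\xi\cdot y,\xi z).
\]
This is a smooth orbifold whose coarse space is projective over a weighted
projective space. It contains $\MDol$ as the complement of the smooth divisor
$Z=\{z=0\}$. By \cite{Deligne,Steenbrink}, the spectral sequence of
$\Omega^\bullet_{\overline M}(\log Z)$ degenerates at $E_1$ and gives the Hodge
filtration. In particular $\C^*$ acts trivially on its first page.

The action on $\MDol$ extends by $[y,z]\mapsto[y,\xi^{-1}z]$. It is trivial on $Z$
and on $\Omega^p(\log Z)|_Z$, and it has nonzero weight on $\cO(kZ)|_Z$ for
$k\ge1$. Since
\[
\sH^{p,q}=\varinjlim_kH^q\big(\overline M,\Omega^p(\log Z)(kZ)\big),
\]
the weight zero part of $\sH^{p,q}$ is $H^q(\overline M,\Omega^p(\log Z))$. So the
map from the logarithmic spectral sequence to that of $\MDol$ is an isomorphism on
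$E_2$.
\end{proof}

\subsection{Degeneration}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
By Propositions \ref{prop:lefschetz} and \ref{prop:bockstein} and Lemma
\ref{lem:E2}, Theorem \ref{thm:exchange} applies. On $\MdR$ the form $\sigma$
gives $\Omega^p\cong\Omega^{2d-p}$. Hence
\begin{equation}\label{eq:bound}
\dim H^q(\MdR,\Omega^p)\le\dim H^q(\sH^{2d-p,\bullet},\delta)
\le\dim\Gr^P_pH^{p+q}.
\end{equation}
The right sides add up to $\dim H^*$. The left sides add up to at least
$\dim H^*$, because the Hodge to de Rham spectral sequence of $\MdR$ converges to
$H^*$ by Grothendieck's comparison theorem. So equality holds in \eqref{eq:bound}
for all $p$ and $q$, and the spectral sequence degenerates at $E_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:O}]
Degeneration gives $H^0(\MdR,\cO)=H^0(\MdR,\C)$. By \eqref{eq:bound} it remains to
show that $P_0H^k=0$ for $k>0$. Lemma \ref{lem:amplitude} gives $\sV_0^{p,q}=0$
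for $q>0$. By (b) and Lemma \ref{lem:E2}, the pure Hodge structure $P_0H^k$ is
then entirely of type $(k,0)$. Hodge symmetry forces it to vanish for $k>0$.
\end{proof}

\subsection{Opposite filtrations}
We need a lemma from linear algebra.

\begin{Lemma}\label{lem:opposite}
Let $\gamma$ be a nilpotent endomorphism of a finite dimensional vector space. Let
$P$ be an increasing and $F$ a decreasing finite filtration, with
$\gamma P_p\subset P_{p+2}$ and $\gamma F^p\subset F^{p+2}$. Suppose that
$\gamma^i$ induces isomorphisms $\Gr^P_{d-i}\cong\Gr^P_{d+i}$ and
$\Gr_F^{d-i}\cong\Gr_F^{d+i}$ for all $i\ge0$, and that
$\dim\Gr^P_p=\dim\Gr_F^p$ for all $p$. Then $F^{p+1}$ and $P_p$ are complementary
for all $p$.
\end{Lemma}

\begin{proof}
The hypotheses say that $F$ is the monodromy filtration of $\gamma$, centered at
$d$. Hence the Jordan type of $\gamma$ is determined by the numbers
$\dim\Gr_F^p$, and
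\begin{equation}\label{eq:monodromy}
F^{d+\ell}=\sum_{j\ge0,\ 2j\ge\ell}\gamma^j\big(\ker\gamma^{2j-\ell+1}\big).
\end{equation}
Let $\bar\gamma$ be the operator of degree two induced on $\Gr^P$. Its Jordan type
is determined in the same way by the numbers $\dim\Gr_p^P$, so it equals that of
$\gamma$. The inclusions $\Gr^P(\ker\gamma^k)\subset\ker\bar\gamma^k$ are thus
equalities. It follows that $\Gr^P(F^{d+\ell})$ contains the right side of
\eqref{eq:monodromy} formed with $\bar\gamma$, which is
$\bigoplus_{r\ge d+\ell}\Gr^P_r$. The two spaces have the same dimension, so they
are equal. This is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By part (1), every global algebraic form on $\MdR$ is closed. In particular
$\sigma$ is closed on every fiber of $\cM$. Let $\gamma\in F^2H^2$ be its class on
$\MdR$. Since $\sigma^i:\Omega^{d-i}\to\Omega^{d+i}$ is an isomorphism, cup
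product with $\gamma$ satisfies the hypotheses of Lemma \ref{lem:opposite} for
$F$. The graded dimensions of $F$ and $P$ agree, because equality holds in
\eqref{eq:bound}. Like any class of degree two, $\gamma$ maps $P_p$ into
$P_{p+2}$. It remains to check the isomorphisms on $\Gr^P$.

Since $\sigma$ has weight one, its class on the fiber over $\lambda$ is
$\lambda\gamma$. So $\gamma$ is the Gauss--Manin derivative of $[\sigma]$ at
$\lambda=0$. By the formula of Griffiths and Katz--Oda \cite[\S1.4]{Katz}, this
derivative lifts to $\HH^2(\MDol,\Omega^{\ge1})$, with image
$\pm\kappa_a\lrcorner\,\sigma=\pm\eta_a$ in $\sH^{1,1}$. Hence $\gamma$ maps
$F^p_{\mathsf{Dol}}$ into $F^{p+1}_{\mathsf{Dol}}$, and it acts as
$\pm L_{\eta_a}$ on
\[
\Gr_{F_{\mathsf{Dol}}}\Gr^P_rH^*=H^*(\sV_r,\partial).
\]
By (c) and Proposition \ref{prop:lefschetz}, $L_{\eta_a}^i$ is an isomorphism of
complexes $(\sV_{d-i},\partial)\to(\sV_{d+i},\partial)$. So
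$\gamma^i:\Gr^P_{d-i}H^*\to\Gr^P_{d+i}H^*$ is an isomorphism, and Lemma
\ref{lem:opposite} applies. Consequently $F^pH^{p+q}\cap P_pH^{p+q}$ projects
isomorphically onto both $H^q(\MdR,\Omega^p)$ and $\Gr^P_pH^{p+q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
The cohomology of $\MDol$ is pure. The Hodge decomposition and Lemma \ref{lem:E2}
therefore give isomorphisms of algebras
\[
H^*\cong\Gr_{F_{\mathsf{Dol}}}H^*\cong H^*(\sH,\partial).
\]
Since $P_rH^*$ is a Hodge substructure, (b) shows that it corresponds to the image
of $P_r\sH\cap\ker\partial$. So $P$ is multiplicative by Theorem
\ref{thm:hodgemult}. The filtration $F$ is multiplicative by its definition, and
the remaining statements follow from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
Take $D$ to be one point, with the trivial flag and weight $-e/n$. Assumption A
then says that $\gcd(n,e)=1$, and $\MDol$ is the usual moduli space of stable
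Higgs bundles of degree $e$. By \cite{MS,HMMS}, the nonabelian Hodge
correspondence identifies $P_pH^*(\MDol)$ with
$W_{2p}H^*(M_{\mathsf B})=W_{2p+1}H^*(M_{\mathsf B})$. Now apply Theorem
\ref{thm:main}.
\end{proof}

\section{The four-punctured sphere and other examples}\label{sec:examples}

Write $h^{p,q}=\dim H^q(\MdR,\Omega^p)$.

\subsection{Rank one}
Here $\MDol$ is the product of a Jacobian with a vector space, and $H^k$ has
perversity $k$. If $X$ has genus $g$, Theorem \ref{thm:main} gives
$h^{p,0}=\binom{2g}{p}$ and $h^{p,q}=0$ for $q>0$. This agrees with
\cite{Laumon,Rothstein}, since $\MdR$ is a torsor under an algebraic group and so
has trivial cotangent bundle.

\subsection{The four-punctured sphere}
Take $\SL(2,\C)$ with full flags at four points of $\C\mathbb P^1$. Then $\MDol$
is an elliptic surface which retracts onto an affine $D_4$ configuration of five
rational curves; see \cite[\S5.1]{CFW}. The subspace $P_1H^2$ is the kernel of
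restriction to a smooth fiber, and it has dimension four. For every $\nu$,
including those for which reducible connections occur, the nonzero Hodge numbers
are
\[
h^{0,0}=1,\qquad h^{1,1}=4,\qquad h^{2,0}=1.
\]
The case $p=0$ recovers the theorem of Arinkin--Lysenko. The case $p=1$ says that
$\MdR$ has no nonzero algebraic vector fields, and that its space of first order
deformations has dimension four, the number of residual parameters.

\subsection{Genus two}
Take $\SL(2,\C)$ in odd degree on a curve of genus two, with one scalar residue.
Then $\MDol$ has dimension six and Poincar\'e polynomial
$1+t^2+4t^3+2t^4+34t^5+2t^6$. Its perverse filtration is determined in
\cite{dCHM}. This gives the following Hodge numbers, and all others vanish.
\[
\begin{array}{|c|c|c|c|c|c|c|c|}\hline
 &\cO&\Omega^1&\Omega^2&\Omega^3&\Omega^4&\Omega^5&\Omega^6\\\hline
H^0&1&0&1&0&1&0&1\\\hline
H^1&0&0&4&0&4&0&0\\\hline
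H^2&0&0&1&30&1&0&0\\\hline
\end{array}
\]
In particular the tangent bundle of $\MdR$ has no cohomology at all. The entry
$30$ is the part of $H^5$ on which the $2$-torsion of the Jacobian acts
nontrivially.

\appendix
\section{The parabolic determinant class}

We recall the standard ampleness statement used in Proposition
\ref{prop:lefschetz}, in our normalization.

\begin{Lemma}\label{lem:ample}
There is an $a\in\fa_1$ such that $-\eta_a$ is a rational class which is
relatively ample for $\widetilde\pi$.
\end{Lemma}

\begin{proof}
Suppose first that the determinant is free, and take $a=(1,\alpha)$. Ampleness on
the fibers of a proper map is an open condition, and $\C^*$ contracts
$B\times\fa_0$ to the origin. So it suffices to prove ampleness on $\pi^{-1}(0)$.

Choose a Galois cover $Y\to X$ with group $\Gamma$ and of genus at least two,
possibly branched outside $D$, whose ramification index $N_x$ over each $x\in D$
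clears the denominators of the $\alpha_j(x)$. The orbifold correspondence
\cite{Biswas,NS} works in families. It sends a stable strongly parabolic Higgs
bundle to a stable $\Gamma$-equivariant Higgs bundle on $Y$, whose underlying
Higgs bundle is polystable of degree zero. A polystable Higgs bundle has finitely
many $\Gamma$-equivariant structures up to isomorphism. We therefore obtain a
finite morphism from the projective variety $\pi^{-1}(0)$ to the moduli space of
semistable Higgs bundles of degree zero on $Y$.

By Grothendieck--Riemann--Roch, the ample class from the construction of that
moduli space \cite{SimpsonModuli} pulls back to a positive multiple of
$-\rho_*\ch_2(\EE_Y)$, where $\EE_Y$ is the resulting family on $Y$. This family
is obtained from the pullback of $\EE$ by elementary modifications. In $K$-theory
they add $N_x\alpha_j(x)$ copies of $\gr_{x,j}\EE$ at each of the $|\Gamma|/N_x$
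points above $x$. Hence $\rho_*\ch_2(\EE_Y)=|\Gamma|\,\eta_{(1,\alpha)}$, which
proves the claim.

In the $\SL(n,\C)$ case, add a constant $c_x$ to all the $\alpha_j(x)$ so as to
obtain a point $a\in\fa_1$. Since
$\sum_x\Res_x\nabla_L=-e=\sum m_j(x)\alpha_j(x)$, we have $\sum_xc_x=0$. The
determinant is fixed, so $c_1(\EE_x)$ does not depend on $x$. Thus $\eta_a$ is the
restriction of $\eta_{(1,\alpha)}$.
\end{proof}

\end{document}
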